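\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BI}{\mathbb{I}}
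\newcommand{\CC}{\mathcal{C}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}

\begin{document}

\title[Cohomology of small quantum supergroups]{Cohomology of Small General Linear Quantum Supergroups and Frobenius Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the cohomology ring of the small quantum supergroup of $\gl(m|n)$ at any root of unity of odd order $\ell\geq3$, and that of the first Frobenius kernel of $\GL(m|n)$ in any odd characteristic $\ell$. It is the coordinate ring of the transversal slice to the orbit of Jordan type $((\ell-1)^n,1^m)$ in the variety of matrices with $x^\ell=0$. For $n=0$, this determines the restricted cohomology ring of $\gl_m$ in all odd characteristics.
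\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}

Let $\mathfrak g$ be a simple Lie algebra with Coxeter number $h$. Ginzburg and Kumar~\cite{gk} identified the cohomology ring of the small quantum group of $\mathfrak g$, at suitable roots of unity of order $\ell>h$, with the ring of functions on the nilpotent cone. Their model was the theorem of Friedlander--Parshall~\cite{fp} and Andersen--Jantzen~\cite{aj} on restricted enveloping algebras in characteristic $p>h$. These computations are the starting point of the geometric approach to representations in both settings. The quantum statement was extended to small $\ell$ in~\cite{bnpp}. In characteristic $p<h$, the general description of~\cite{sfb} holds only up to nilpotent elements and $p$-th powers.

Quantum supergroups are by now well understood for generic $q$. Hong and Tsymbaliuk~\cite{ht} identify their Drinfeld--Jimbo and RLL realizations in the general linear and orthosymplectic types; see~\cite{hl,nt} for recent progress on Yangians and loop algebras. Much less is known at roots of unity. The cohomology ring is finitely generated, by~\cite{aapw} for small quantum supergroups and by~\cite{dr} for finite supergroup schemes. Drupieski and Kujawa~\cite{dk} described its spectrum for the Frobenius kernels of $\GL(m|n)$ up to a finite surjective morphism. We are not aware of a computation of the ring itself outside very small ranks. The classical proofs bound the weights in the exterior algebra of a nilradical. Odd roots contribute a symmetric algebra instead, so that no such bound exists, however large $\ell$ is.

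In this paper we compute the ring for $\gl(m|n)$. Let $X$, $Y$, $P$, $Q$ be matrices of commuting variables, of sizes $m\times m$, $n\times n$, $n\times m$, $m\times n$. The entries of $X$, $Y$ have degree $2$, and those of $P$, $Q$ have degree $\ell$. Let $\CR$ be the quotient of the polynomial ring in these entries by the relations
\begin{equation}\label{eq:relations}
\begin{gathered}
 PX=YP,\qquad XQ=QY,\qquad QP=X^\ell,\qquad PQ=Y^\ell,\\
 \det(1-zX)=\det(1-zY),
\end{gathered}
\end{equation}
where the last one is imposed coefficientwise in $z$. Our main result, Theorems~\ref{thm:quantum} and~\ref{thm:modular}, is a $\GL_m\times\GL_n$-equivariant isomorphism of graded algebras
\begin{equation}\label{eq:main}
 H^\bullet(\fu,\BK)\simeq\CR\qquad\text{for all $m,n\geq0$ and all odd $\ell\geq3$}.
\end{equation}
Here $\fu$ is either the small quantum supergroup over $\BK=\BC$ at a primitive $\ell$-th root of unity, or the restricted enveloping superalgebra over an algebraically closed field $\BK$ of characteristic $\ell$.

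The spectrum of $\CR$ is the slice to the nilpotent orbit of type $((\ell-1)^n,1^m)$ inside $\{x\in\gl_{m+(\ell-1)n}\mid x^\ell=0\}$. For $\gl(1|1)$ it is the Kleinian singularity $A_{\ell-1}$. For $n=0$, the quantum case of~\eqref{eq:main} is essentially contained in~\cite{bnpp,gk}, whereas the modular case is, to our knowledge, new for $\ell<m$.

We do not compute the cohomology of a Borel subalgebra. Instead, we resolve Frobenius twists of exterior powers by Kac modules, with multiplicities given by the ribbon tableaux of~\cite{llt}. A parity argument in the style of Cline--Parshall--Scott~\cite{cps} shows that all extensions between such twists come from large rank. There they are detected by a product of copies of $\gl(1|1)$, which is supplied by the RLL-realization. In characteristic $p$, the generators go back to~\cite{fs,dr}, and the first line of~\eqref{eq:relations} to~\cite{dr,dk}. The geometric input is the reducedness theorem of~\cite{mwy,w} and the results of~\cite{do,kp,mvdk} on closures of conjugacy classes.

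Even $\ell$ and the orthosymplectic types are not treated here, see Remark~\ref{rem:osp}.

\subsection{Outline}

The paper is organized as follows:
\begin{itemize}\itemsep=0pt
\item In Section~\ref{sec:setup}, we fix notation for the quantum and modular cases, and construct block subalgebras from the RLL-realization.
\item In Section~\ref{sec:slice}, we identify the spectrum of $\CR$ with a slice and derive its properties, see Proposition~\ref{prop:R}.
\item In Section~\ref{sec:ext}, we compute the extensions between Frobenius twists. The key statement is Proposition~\ref{prop:ext}.
\item In Section~\ref{sec:classes}, we construct the classes $X$, $Y$, $P$, $Q$ and study them in large rank.
\item In Section~\ref{sec:main}, we prove~\eqref{eq:main}, first in the quantum case and then, using that case, in the modular one.
\end{itemize}

\section{General linear quantum supergroups at roots of unity}\label{sec:setup}

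\subsection{The superalgebras $U$ and $\fu$}

Fix an odd integer $\ell\geq3$. Let $V=V_0\oplus V_1$ be the superspace with basis $v_a$ indexed by
\[
 \BI=\{-m<\dots<-1<1<\dots<n\},
\]
where $v_a$ is even for $a<0$ and odd for $a>0$. We call $(m|n)$ the \emph{rank}. The weight lattice has basis $\varepsilon_a$, $a\in\BI$. The \emph{level} of a weight is the sum of its coordinates with $a>0$. We consider two cases in parallel:
\begin{itemize}\itemsep=0pt
\item \textbf{Quantum case.} Here $\BK=\BC$ and $q$ is a primitive $\ell$-th root of unity. Let $U$ be the specialization of the divided power form of $U_q(\gl(V))$, modulo $(q^{H_a})^\ell=1$. Let $\fu$ be the subalgebra generated by the $e_i$, $f_i$, $q^{H_a}$. The notation for the generators is that of~\cite[Section~2]{ht}.
\item \textbf{Modular case.} Here $\BK$ is algebraically closed of characteristic $\ell$, and $q=1$. Let $U$ be the superalgebra of distributions on $\GL(m|n)$. Let $\fu$ be the restricted enveloping superalgebra of $\gl(m|n)$, whose modules are those of the first Frobenius kernel.
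\end{itemize}

Let $\CC$ be the category of locally finite weight $U$-modules, in which the parity of a weight vector is its level modulo $2$. Its finite-dimensional objects have a contravariant duality $M\mapsto M^\vee$ preserving characters. We set
\[
 G=\GL(V_0)\times\GL(V_1),\qquad A=\bigoplus_{j\geq0}A_j,\qquad A_j=\Ext^j_\fu(\BK,\BK).
\]
As for any Hopf superalgebra, homogeneous $x\in A_i$ and $y\in A_j$ satisfy
\begin{equation}\label{eq:sign}
 xy=(-1)^{ij+|x||y|}yx.
\end{equation}

Let $U_0\subset U$ and $\fu_0\subset\fu$ be the Hopf subalgebras attached to $\gl_m\oplus\gl_n$. We use their standard representation theory, for which see~\cite{jan,pw}. Let $U^+$ and $U^-$ be obtained from $U_0$ by adjoining the odd generator $e$ and $f$, respectively. These are graded Hopf superalgebras, and hence smash products $U^\pm=\Lambda^\pm\rtimes U_0$, where $\Lambda^\pm$ is generated by its part of level $\mp1$. By the PBW theorem~\cite{bk,ek,z}, the algebras $\Lambda^-$ and $\Lambda^+$ have the characters of the exterior algebras of $V_0^*\otimes V_1$ and of its dual, and
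\begin{equation}\label{eq:triangular}
 U=\Lambda^-\otimes U_0\otimes\Lambda^+,\qquad \fu=\Lambda^-\otimes\fu_0\otimes\Lambda^+,
\end{equation}
with the factors taken in any order.

\subsection{Frobenius twists}

By~\eqref{eq:triangular}, the subalgebra $\fu$ is normal in $U$, with the same quotient as $\fu_0$ in $U_0$. Thus the Frobenius twist $T\mapsto T^{(1)}$ identifies rational $G$-modules with the objects of $\CC$ on which $\fu$ acts trivially. Injective objects of $\CC$ are summands of modules coinduced from injective integrable $U_0$-modules. By~\eqref{eq:triangular} and the corresponding fact for $\fu_0$, they are injective over $\fu$. Therefore $G$ acts on the algebra $A$, and there is a spectral sequence
\begin{equation}\label{eq:LHS}
 \Ext^s_G(T,A_j\otimes T')\Longrightarrow\Ext_\CC^{s+j}\bigl(T^{(1)},T'^{(1)}\bigr).
\end{equation}
Its edge map is the restriction to $\fu$:
\begin{equation}\label{eq:edge}
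 \Ext_\CC^{j}\bigl(T^{(1)},T'^{(1)}\bigr)\longrightarrow\bigl(A_j\otimes\Hom(T,T')\bigr)^G.
\end{equation}
So every extension class gives a $G$-invariant matrix with \emph{entries} in $A_j$. In the quantum case, $G$ is linearly reductive and~\eqref{eq:edge} is bijective.

For $r\geq m,n$, the algebras of rank $(m|n)$ are Hopf subalgebras of those of rank $(r|r)$. For a module $M$ in rank $(r|r)$, its \emph{truncation} $\tau M$ is the sum of the weight spaces whose weights are supported on $\BI$. The functor $\tau$ is a direct summand of the restriction functor, and it commutes with duality. In particular, the entries of a truncated class $\tau(\xi)$ are restrictions of entries of $\xi$.

\subsection{RLL-realization and block subalgebras}

A partition of $\BI$ into blocks is called \emph{admissible} if every block is an interval or a pair $\{-j,j\}$. For a block $I$, let $V_I$ be the span of the $v_a$ with $a\in I$, and let $\fu_I$ be the algebra $\fu$ of the superspace $V_I$.

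\begin{Lemma}\label{lem:blocks}
For an admissible partition, there is a weight-preserving morphism of augmented superalgebras $\bigotimes_I\fu_I\to\fu$. Under it, $V_I^{\otimes d}$ is a direct summand of $V^{\otimes d}$, on which $\fu_I$ acts in the usual way and the other factors act through the counit.
\end{Lemma}

\begin{proof}
In the modular case, take block diagonal matrices. In the quantum case, intervals give the usual inclusions. For pairs we use the generators $l^\pm_{ab}$ of the RLL-realization~\cite[Section~3]{ht}. Up to invertible factors they are quantum root vectors, so they lie in $\fu$.

The $(E_{ab}\otimes E_{cd})$-component of an RLL-relation involves only $l_{ab}$, $l_{cd}$, $l_{ad}$, $l_{cb}$. Hence the generators with indices in $\{-j,j\}$ satisfy the relations of rank $(1|1)$. Two different blocks are nested or separated. For $a,b$ in one of them and $c,d$ in the other, the terms with $l_{ad}$, $l_{cb}$ vanish or cancel, so that $l_{ab}$ and $l_{cd}$ supercommute.

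The last claim is clear from weights, except for the action of $\fu_I$ for a pair $I=\{a,b\}$. An off-diagonal $l^\pm_{cd}$ acts on $V$ by a multiple of $E_{cd}$. Thus every term in the iterated matrix coproduct of $l^\pm_{ab}$ that involves an index outside $I$ kills $V_I^{\otimes d}$.
\end{proof}

In rank $(1|1)$, the principal block of $\fu$ is the exterior algebra on $e$, $f$, extended by a grading modulo $\ell$. Hence
\begin{equation}\label{eq:gl11}
 A=\BK\bigl[xy,x^\ell,y^\ell\bigr]\subset\BK[x,y]\qquad\text{in rank $(1|1)$},
\end{equation}
where $x$, $y$ have degree $1$ and are dual to $f$, $e$. For the block $\{-j,j\}$ we denote them by $x_j$, $y_j$.

\section{Transversal slices}\label{sec:slice}

\subsection{The scheme $\CM$}

Let $\CS$ be the graded polynomial ring over $\BK$ in the entries of
\[
 X\in\End(V_0),\qquad Y\in\End(V_1),\qquad P\in\Hom(V_0,V_1),\qquad Q\in\Hom(V_1,V_0).
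\]
Let $\CR=\bigoplus_j\CR_j$ be its quotient by~\eqref{eq:relations}, and let $\CM=\operatorname{Spec}\CR$. Put $N=m+(\ell-1)n$ and consider the scheme
\[
 \CN=\bigl\{x\in\End(\BK^N)\mid x^\ell=0,\ \det(z-x)=z^N\bigr\}.
\]
It is reduced, by~\cite{w} in characteristic $0$ and by~\cite{mwy} in general. It is thus the closure of a conjugacy class. Such a closure is normal and Cohen--Macaulay, and its coordinate ring has a good $\GL_N$-filtration~\cite{do,kp,mvdk}.

Let $\CY\subset\CN\times\Hom(V,\BK^N)$ be the open subscheme of pairs $(x,\iota)$ for which the map
\begin{equation}\label{eq:frame}
 V_0\oplus V_1^{\oplus(\ell-1)}\to\BK^N,\qquad (v,w_0,\dots,w_{\ell-2})\mapsto\iota v+\sum_i x^i\iota w_i
\end{equation}
is invertible. Let $C$ be the vector space of polynomials in $\Hom(V_0,V_1)[z]$ of degree at most $\ell-3$.

\begin{Lemma}\label{lem:slice}
There is a $\GL_N\times G$-equivariant isomorphism of schemes $\CY\simeq\GL_N\times C\times\CM$.
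\end{Lemma}

\begin{proof}
We argue with points over an arbitrary commutative $\BK$-algebra. The factor $\GL_N$ records~\eqref{eq:frame}. Once~\eqref{eq:frame} is made the identity, $x$ is determined by its values on $V_0$ and on the last copy of $V_1$. Equivalently, $x$ is the multiplication by $z$ on the cokernel of a unique endomorphism of $V[z]$ of the form
\[
 g(z)=\begin{pmatrix}z-X&Q\\-P(z)&D(z)\end{pmatrix},\qquad \deg P\leq\ell-2,\qquad D\text{ monic of degree }\ell-1.
\]
We have $\det g(z)=\det(z-x)$.

An element $c=\sum c_iz^i\in C$ acts on $\CY$ by adding $\sum x^i\iota c_i$ to $\iota|_{V_0}$. This fixes $X$ and replaces $P(z)$ by $P(z)+c(z)(z-X)$. By division with remainder, there is a unique $c$ that makes $P$ constant. It remains to identify the locus where $P$ is constant with $\CM$.

The equation $x^\ell=0$ says that $g'=z^\ell g^{-1}$ is a polynomial. As $P$ is constant, $g$ is the product of $\diag(z,z^{\ell-1})$ with a series $1+O(z^{-1})$, on either side. Therefore a polynomial $g'$ has the form
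\[
 g'(z)=\begin{pmatrix}D'(z)&-Q'\\P'&z-Y\end{pmatrix}
\]
with constant $P'$, $Q'$, $Y$. The upper right block of $gg'=z^\ell$ gives $Q'=Q$ and $XQ=QY$. The lower left block of $g'g=z^\ell$ gives $P'=P$ and $PX=YP$. The diagonal blocks of $gg'=z^\ell$ give
\[
 D'=\sum_{i=0}^{\ell-1}z^{\ell-1-i}X^i,\qquad QP=X^\ell,\qquad D=\sum_{i=0}^{\ell-1}z^{\ell-1-i}Y^i,\qquad PQ=Y^\ell.
\]
Conversely, these equations imply $gg'=z^\ell$. Finally,
\[
 g\begin{pmatrix}1&-Q\\0&z-Y\end{pmatrix}=\begin{pmatrix}z-X&0\\-P&z^\ell\end{pmatrix},
\]
so that $\det g=z^N$ is equivalent to the last relation of~\eqref{eq:relations}.
\end{proof}

\begin{Remark}\label{rem:MV}
The matrices $x$ with constant $P$ form the slice of Mirkovi\'c and Vybornov~\cite{mv} through the nilpotent matrix of type $((\ell-1)^n,1^m)$. By their theorem, over $\BC$ the variety $\CM$ is also a slice in the affine Grassmannian and an affine quiver variety of type $A$.
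\end{Remark}

\subsection{Properties of the ring $\CR$}

Write $|m-n|=c\ell+s$ with $0\leq s<\ell$. The \emph{standard partition} of $\BI$ consists of all pairs $\{-j,j\}$ with $j\leq\min(m,n)$, together with $c$ intervals of length $\ell$ and one of length $s$. Let $\CZ\subset\CM$ be the set of points that are block diagonal for this partition and have the following form:
\begin{itemize}\itemsep=0pt
\item on the $j$-th pair, $(X,Y,P,Q)=(z_j,z_j,P_j,Q_j)$ with $P_jQ_j=z_j^\ell$;
\item on each interval, $X$ (if $m>n$) or $Y$ (if $m<n$) is an arbitrary nilpotent matrix.
\end{itemize}

\begin{Proposition}\label{prop:R}\quad
\begin{itemize}\itemsep=0pt
\item[$(a)$] The ring $\CR$ is a normal Cohen--Macaulay domain.
\item[$(b)$] The set $G\cdot\CZ$ is dense in $\CM$.
\item[$(c)$] Each $\CR_j$ has a good $G$-filtration, and its character does not depend on $\BK$.
\end{itemize}
\end{Proposition}

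\begin{proof}
(a) This follows from Lemma~\ref{lem:slice} and the properties of $\CN$.

(b) By symmetry, assume $m\geq n$. The locus where $Y$ has $n$ distinct nonzero eigenvalues is open and nonempty, hence dense. On it, $X$ has the same simple nonzero eigenvalues, and a nilpotent part $X_0$ of size $m-n$. The maps $P$, $Q$ respect the generalized eigenspaces, so $X_0^\ell=0$. Any such $X_0$ lies in the closure of the class of Jordan type $(\ell^c,s)$.

(c) The ring of functions on $\Hom(V,\BK^N)$ has a good $\GL_N\times G$-filtration, by the Cauchy filtration. Good filtrations are preserved by tensor products, filtered colimits, direct summands, and invariants of a direct factor of the group~\cite[Chapter~II.4]{jan}. Since $\CY$ is the nonvanishing locus of a semi-invariant, $\BK[\CY]$ has a good filtration. So do $\BK[\CY]^{\GL_N}=\BK[C]\otimes\CR$ and its summand $\CR_j$.

Now let $\BK$ have characteristic $\ell$, and let $\CR_\BZ$ be defined by~\eqref{eq:relations} over $\BZ$. The points described in the proof of (b) lift to the Witt vectors of $\BK$, as one sees by putting $X_0$ in Jordan form. Hence a torsion element of $\CR_\BZ$ vanishes on a dense subset of the reduced scheme $\CM$, and so is divisible by $\ell$. In each degree the torsion subgroup is thus finite and $\ell$-divisible. It therefore has order prime to $\ell$, which gives the equality of characters.
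\end{proof}

\section{Extensions between Frobenius twists}\label{sec:ext}

\subsection{Kac modules}

For a $U_0$-module $M$, put $K(M)=U\otimes_{U^+}M$, where $\Lambda^+$ acts on $M$ trivially. The functor $K$ is exact, and $K(M)\simeq\Lambda^-\otimes M$ over $U^-$. The tensor identity gives
\begin{equation}\label{eq:tensor}
 K(M)\otimes T^{(1)}\simeq K\bigl(M\otimes T^{(1)}\bigr).
\end{equation}
Let $\mu$ and $\nu$ be partitions with at most $m$ and $n$ rows. Let $\Delta(\mu,\nu)$ be the Weyl module over $U_0$ of highest weight $-\sum\mu_i\varepsilon_{-i}+\sum\nu_j\varepsilon_j$, and put $K(\mu,\nu)=K(\Delta(\mu,\nu))$. If $\mu$ or $\nu$ has too many rows, we set $K(\mu,\nu)=0$.

\begin{Lemma}\label{lem:kac}\quad
\begin{itemize}\itemsep=0pt
\item[$(a)$] For nonzero Kac modules, $\Ext^j_\CC(K(\mu,\nu),K(\mu',\nu')^\vee)$ is $\BK$ if $j=0$ and $(\mu,\nu)=(\mu',\nu')$, and is zero otherwise.
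\item[$(b)$] We have $\tau K(\mu,\nu)\simeq K(\mu,\nu)$.
\item[$(c)$] There is a resolution $\cdots\to K(W_1)\to K(W_0)\to\BK\to0$ in $\CC$, where $W_d$ has a filtration with factors $\Delta(\lambda,\lambda)$, one for each partition $\lambda$ of $d$ with at most $\min(m,n)$ rows.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Over $U^+$, the module $K(\mu',\nu')^\vee$ is coinduced from $\Delta(\mu',\nu')^\vee$. Two applications of Frobenius reciprocity reduce the claim to the same statement for Weyl modules over $U_0$.

(b) The character of $K(\mu,\nu)$ is $s_\mu(\xi)s_\nu(\eta)\prod(1+\xi_i\eta_j)$, where $\xi_i=e^{-\varepsilon_{-i}}$ and $\eta_j=e^{\varepsilon_j}$. Truncation sets the extra variables to zero, so both sides have the same character. If they are nonzero, then $\tau K(\mu,\nu)$ is generated by its highest weight vector, and so is a quotient of the right-hand side.

(c) The generating space of $\Lambda^-$ is the simple $U_0$-module $V_0^*\otimes V_1$. Since $\ell\geq3$, its tensor square is semisimple and multiplicity free. By characters, the quadratic relations of $\Lambda^-$ are
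\[
 \bigl(S^2V_0^*\otimes S^2V_1\bigr)\oplus\bigl({\textstyle\bigwedge^2}V_0^*\otimes{\textstyle\bigwedge^2}V_1\bigr).
\]
They define the quadratic dual of the algebra of $m\times n$ quantum matrices. The latter has a PBW basis, so it is Koszul and its dual has dimension $2^{mn}$. Hence $\Lambda^-$ has no further relations and is Koszul. The $U_0$-module $W_d=\Tor_d^{\Lambda^-}(\BK,\BK)$ is dual to the degree $d$ part of the quantum matrix algebra. The Cauchy filtration~\cite{hh} gives the required filtration of $W_d$.

Put $\Omega^0=\BK$, and suppose that $\Omega^d\in\CC$ is the $d$-th syzygy of $\BK$ over $\Lambda^-$. By Koszulity, it is generated over $\Lambda^-$ by its part of level $d$, which is $W_d$. As $d$ is the lowest level, $\Lambda^+$ acts on $W_d$ trivially. We obtain a morphism $K(W_d)\to\Omega^d$ in $\CC$, which is a minimal free cover over $\Lambda^-$. Let $\Omega^{d+1}$ be its kernel and continue.
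\end{proof}

\subsection{Ribbon operators}

We say that an object of a derived category is \emph{built from} a finite list of objects if it is an iterated extension of them, with each member of the list used once.

Encode a partition $\lambda$ with at most $n$ rows by the strictly decreasing sequence $\beta_i=\lambda_i+n-i$. Given $J\subset\{1,\dots,n\}$, add $\ell$ to the $\beta_j$ with $j\in J$. If the resulting entries are distinct, sorting them gives a partition $\lambda^J$, and we let $h(J)$ be the length of the sorting permutation. Define an operator on the $\BZ[t]$-span of these partitions by
\[
 B_k\lambda=\sum_{|J|=k}t^{h(J)}\lambda^J,
\]
where the sets $J$ that produce equal entries are omitted. We use the same notation with $m$ in place of $n$.

Thus $B_1$ adds a ribbon (rim hook) of size $\ell$ in all possible ways, and the exponent of $t$ is its leg length. In general, by shifting the entries one at a time starting from the largest, $\lambda^J$ is obtained from $\lambda$ by adding $k$ ribbons of total leg length $h(J)$. Let $\sgn(\lambda)\in\BZ_2$ be the total leg length of a sequence of ribbons that leads from the $\ell$-core of $\lambda$ to $\lambda$. It does not depend on the sequence~\cite[Section~2.7]{jk}, and therefore
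\begin{equation}\label{eq:sgn}
 h(J)\equiv\sgn(\lambda^J)+\sgn(\lambda)\pmod 2.
\end{equation}

\begin{Lemma}\label{lem:ribbon}
In the derived category of integrable $U_0$-modules, $\Delta(\mu,\nu)\otimes(\bigwedge^kV_1)^{(1)}$ is built from the objects $\Delta(\mu,\nu^J)[h(J)]$ with $|J|=k$. Likewise, $\Delta(\mu,\nu)\otimes(\bigwedge^kV_0^*)^{(1)}$ is built from the $\Delta(\mu^J,\nu)[h(J)]$.
\end{Lemma}

\begin{proof}
The two statements are symmetric. We prove the dual of the first, which involves only the factor $\gl_n$. Let $\RInd$ be the derived induction from the negative Borel subgroup, and write weights in the shifted coordinates $\beta$. We use three standard facts, see~\cite[II.4.5 and II.5.4]{jan} and~\cite[Chapter~10]{pw}:
\begin{itemize}\itemsep=0pt
\item if $\beta$ is strictly decreasing, then $\RInd(\beta)$ is the dual Weyl module;
\item if $\beta_i=\beta_{i+1}$, then $\RInd(\beta)=0$;
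\item if $0<\beta_{i+1}-\beta_i<\ell$, then $\RInd(\beta)\simeq\RInd(s_i\beta)[-1]$.
\end{itemize}
By the tensor identity, $\Delta(\nu)^\vee\otimes(\bigwedge^kV_1)^{(1)}$ is built from the $\RInd\bigl(\beta+\ell\sum_{j\in J}\varepsilon_j\bigr)$ with $|J|=k$. Two entries of this sequence, in positions $i<j$, can fail to be strictly decreasing only if $i\notin J$ and $j\in J$. In that case, $0\leq\beta_j+\ell-\beta_i<\ell$. So we may sort the sequence by adjacent transpositions, applying the second or third fact at each step. The result is $0$ or $\Delta(\nu^J)^\vee[-h(J)]$.
\end{proof}

\subsection{The dimension formula}

\begin{Definition}
A \emph{wedge module} is a $G$-module $T$ that is a tensor product of exterior powers of $V_0^*$ and of $V_1$. The operator $B_T$ on pairs of partitions is the composition, over the successive factors of $T$, of $B_k\otimes1$ for $\bigwedge^kV_0^*$ and $1\otimes B_k$ for $\bigwedge^kV_1$.
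\end{Definition}

A wedge module makes sense in every rank and over every field, and $\tau T^{(1)}=T^{(1)}$. Let $\langle-,-\rangle$ be the bilinear form for which the pairs of partitions are orthonormal. Put
\[
 \Theta=\sum_\lambda t^{|\lambda|}\,\lambda\otimes\lambda,
\]
where $\lambda$ runs over the partitions with at most $\min(m,n)$ rows.

\begin{Proposition}\label{prop:ext}
Let $T$, $T'$ be wedge modules.
\begin{itemize}\itemsep=0pt
\item[$(a)$] In both the quantum and the modular case,
\[
 \sum_jt^j\dim\Ext^j_\CC\bigl(T^{(1)},T'^{(1)}\bigr)=\langle B_T\Theta,B_{T'}\Theta\rangle.
\]
\item[$(b)$] Truncation from rank $(r|r)$ to rank $(m|n)$ is surjective on $\Ext^j_\CC(T^{(1)},T'^{(1)})$.
\end{itemize}
\end{Proposition}

\begin{proof}
Fix $j$ and choose $d>j+1$. Let $M$ be the complex $K(W_{d-1})\to\dots\to K(W_0)$ tensored with $T^{(1)}$. The cone of $M\to T^{(1)}$ is a module placed in degree $-d$. Define $M'$ in the same way from $T'$. Since $T'^{(1)}$ is self-dual, we get
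\[
 \Ext^j_\CC\bigl(T^{(1)},T'^{(1)}\bigr)=\Hom\bigl(M,M'^\vee[j]\bigr).
\]
By~\eqref{eq:tensor} and Lemmas~\ref{lem:kac}\,(c) and~\ref{lem:ribbon}, the complex $M$ is built from objects $K(\mu,\nu)[i]$. There is one of them for each term $t^i\mu\otimes\nu$ of $B_T\Theta$ that comes from some $\lambda$ with $|\lambda|<d$. Let $e$ be the level of the weights of $T$. Then $|\nu|=|\lambda|+\ell e$, and~\eqref{eq:sgn} gives
\begin{equation}\label{eq:parity}
 i\equiv|\nu|+\sgn(\mu)+\sgn(\nu)+e\pmod2,
\end{equation}
because the two contributions of $\sgn(\lambda)$ cancel. Similarly, $M'^\vee$ is built from objects $K(\mu',\nu')^\vee[-i']$ that satisfy~\eqref{eq:parity} with the level $e'$ of $T'$.

By Lemma~\ref{lem:kac}\,(a), the graded Hom space from a constituent of $M$ to one of $M'^\vee$ is zero unless $(\mu,\nu)=(\mu',\nu')$. In that case it is one-dimensional and lies in degree $i+i'\equiv e+e'$. All these degrees have the same parity. Hence the long exact sequences that compute $\Hom(M,M'^\vee[\bullet])$ break into short exact sequences, and the dimensions add up. This proves (a).

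For (b), build $M$ and $M'$ in rank $(r|r)$, and apply $\tau$ to all the triangles involved. By Lemma~\ref{lem:kac}\,(b), the truncated long exact sequences break up for the same reason. On a pair of constituents, $\tau$ is surjective: either the target is zero, or it is spanned by the truncation of a morphism that is nonzero in the highest weight. Surjectivity passes through short exact sequences.
\end{proof}

\subsection{Large rank}\label{ssec:stable}

Let $T=(V_0^*)^{\otimes d}\otimes V_1^{\otimes e}$ and $T'=(V_0^*)^{\otimes d'}\otimes V_1^{\otimes e'}$. Then $\Hom(T,T')$ is a tensor product of $d+e'$ \emph{vector} factors $V_0$, $V_1$ and of $d'+e$ \emph{covector} factors $V_0^*$, $V_1^*$. A \emph{matching} $\pi$ is a bijection between these two sets of factors. Let $o(\pi)$ be the number of its pairs whose two members have different parity.

\begin{Proposition}\label{prop:stable}
For fixed $j$ and $r\gg0$, the dimension of $\Ext^j_\CC(T^{(1)},T'^{(1)})$ in rank $(r|r)$ is the coefficient of $t^j$ in
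\begin{equation}\label{eq:stable}
 \prod_{i\geq1}\frac1{1-t^{2i}}\cdot\sum_\pi\frac{t^{\ell\,o(\pi)}}{(1-t^2)^{d+e'}}.
\end{equation}
\end{Proposition}

\begin{proof}
Only partitions of bounded size contribute to a given coefficient in Proposition~\ref{prop:ext}\,(a). We may thus drop the restriction on the number of rows. Then $B=B_1$ and its adjoint satisfy the Heisenberg relation of~\cite{kms,llt}, see also~\cite{lam}:
\[
 B^\dagger B-BB^\dagger=\kappa,\qquad\kappa=1+t^2+\dots+t^{2\ell-2}.
\]
Put $b_0=B\otimes1$ and $b_1=1\otimes B$. Directly from the definition of $\Theta$,
\begin{equation}\label{eq:thermal}
 b_0^\dagger\Theta=t^\ell b_1\Theta,\qquad b_1^\dagger\Theta=t^\ell b_0\Theta.
\end{equation}
So $b_0^\dagger-t^\ell b_1$ and $b_1^\dagger-t^\ell b_0$ annihilate $\Theta$. Over $\BZ[[t]]$, these two operators and their adjoints span the same module as $b_0$, $b_1$, $b_0^\dagger$, $b_1^\dagger$, and all commutators are scalars. Therefore Wick's formula applies to the functional $\omega(w)=\langle\Theta,w\Theta\rangle/\langle\Theta,\Theta\rangle$.

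By~\eqref{eq:thermal} and the symmetry of $\Theta$, we have $\omega(b_0^\dagger b_0)=\kappa+t^{2\ell}\omega(b_0^\dagger b_0)$. Hence
\[
 \omega(b_0^\dagger b_0)=\omega(b_1^\dagger b_1)=\frac1{1-t^2},\qquad
 \omega(b_0b_1)=\omega(b_0^\dagger b_1^\dagger)=\frac{t^\ell}{1-t^2}.
\]
All other contractions in $(b_0^\dagger)^d(b_1^\dagger)^eb_0^{d'}b_1^{e'}$ vanish, by comparing sizes of partitions. Since $\langle\Theta,\Theta\rangle=\prod(1-t^{2i})^{-1}$, we obtain~\eqref{eq:stable}.
\end{proof}

\section{Generators and relations}\label{sec:classes}

\subsection{The classes $X$, $Y$, $P$, $Q$}

\begin{Proposition}\label{prop:classes}
In every rank there are $G$-invariant matrices
\begin{gather*}
 X\in A_2\otimes\End(V_0),\qquad Y\in A_2\otimes\End(V_1),\\
 P\in A_\ell\otimes\Hom(V_0,V_1),\qquad Q\in A_\ell\otimes\Hom(V_1,V_0)
\end{gather*}
with the following properties.
\begin{itemize}\itemsep=0pt
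\item[$(a)$] The matrices of rank $(r|r)$ restrict to those of rank $(m|n)$, extended by zeros.
\item[$(b)$] Their restrictions to the block subalgebra of the standard partition are block diagonal. On the $j$-th pair they equal $(z_j,z_j,P_j,Q_j)$, where $z_j$, $P_j$, $Q_j$ are nonzero multiples of $x_jy_j$, $x_j^\ell$, $y_j^\ell$ and $P_jQ_j=z_j^\ell$. On an interval $I$, the block of $X$ or $Y$ is a nonzero multiple of the corresponding matrix for $\fu_I$.
\end{itemize}
\end{Proposition}

\begin{proof}
\emph{Construction of $X$ and $Y$.} The $R$-matrix defines an action of the Hecke algebra on $V^{\otimes\ell}$ that commutes with $U$. We normalize its generators $\hat R_i$ to act on $v_a\otimes v_a$ by $q$ for $a<0$ and by $-q^{-1}$ for $a>0$. Let $S^\ell V$ be the joint cokernel of the $\hat R_i-q$, and let $\Gamma^\ell V$ be their joint kernel. The symmetrizer $\sum_wq^{l(w)}\hat R_w$ induces a morphism $S^\ell V\to\Gamma^\ell V$.

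In both modules, the weight $\sum k_a\varepsilon_a$ of $V^{\otimes\ell}$ has multiplicity $1$ if $k_a\leq1$ for all $a>0$, and $0$ otherwise. On this weight space the symmetrizer is a unit times $\prod[k_a]_q!$. Thus its kernel and cokernel have exactly the weights $\ell\varepsilon_a$ with $a<0$, and we get an exact sequence
\begin{equation}\label{eq:extension}
 0\to V_0^{(1)}\to S^\ell V\to\Gamma^\ell V\to V_0^{(1)}\to0.
\end{equation}
Let $X$ be the matrix of its class, defined so far up to a nonzero scalar. Replacing the eigenvalue $q$ by $-q^{-1}$ gives $Y$.

In rank $(1|1)$, both middle terms of~\eqref{eq:extension} are two-dimensional. The generator $e$ acts nontrivially on the first and $f$ on the second, so $X$ is a nonzero multiple of $xy$. In any rank, Lemma~\ref{lem:blocks} shows that the restriction of~\eqref{eq:extension} to a block subalgebra is the direct sum of the sequences~\eqref{eq:extension} for the $V_I$ and of an isomorphism between the remaining weight spaces. So $X$ restricts to a block diagonal matrix, whose blocks are nonzero multiples of the matrices $X$ for the $\fu_I$. The same holds for $Y$.

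\emph{Construction of $P$ and $Q$.} Put $T=V_0^*\otimes V_1$. The spaces $\Ext^\ell_\CC(\BK,T^{(1)})$ and $\Ext^\ell_\CC(T^{(1)},\BK)$ are one-dimensional in rank $(r|r)$ for $r\gg0$, by Proposition~\ref{prop:stable}. In rank $(1|1)$, the group $G$ is a torus, and they are spanned by $x^\ell$ and $y^\ell$. By Proposition~\ref{prop:ext}\,(b), they are one-dimensional for all $r\geq1$, and truncation identifies them. Let $P$ and $Q$ be the matrices of generators of these spaces.

In rank $(r|r)$, we normalize $X$, $Y$, $P$, $Q$ so that they truncate to $xy$, $xy$, $x^\ell$, $y^\ell$ in rank $(1|1)$. They are then compatible with truncation, and we define them in rank $(m|n)$ by truncating.

\emph{Proof of} (a). Use the admissible partition into $\BI$ and singletons. The extra entries of $P$ and $Q$ restrict to zero because of their weights. Those of $X$ and $Y$ do so because the algebra $\fu_I$ of a singleton is semisimple.

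\emph{Proof of} (b). The assertion on intervals was proved above. By weights, $P$ and $Q$ become block diagonal, with entries $P_j\in\BK x_j^\ell$ and $Q_j\in\BK y_j^\ell$. By (a), it suffices to check the remaining assertions in rank $(r|r)$. Define $z_j\ne0$ by $X\mapsto\diag(z_j)$. Then $Y\mapsto\diag(\gamma_jz_j)$ and $P_jQ_j=\gamma'_jz_j^\ell$, for some scalars with $\gamma_1=\gamma_1'=1$. We must show that $\gamma_j$ and $\gamma'_j$ do not depend on $j$.

In the modular case this is clear, because $G$ contains permutation matrices that permute the blocks. In the quantum case, Proposition~\ref{prop:ext}\,(a) shows that $A^G$ has Hilbert series $\prod_{i=1}^r(1-t^{2i})^{-1}$. The coefficients of $\det(1+zX)$ lie in $A^G$ and restrict to the elementary symmetric polynomials in the $z_j$. Hence they generate $A^G$, and every invariant restricts to a symmetric polynomial. It remains to apply this to $\tr Y$ and $\tr(QP)$.
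\end{proof}

For each entry of the four matrices, the degree and the parity agree modulo $2$. By~\eqref{eq:sign}, these entries commute. They define a $G$-equivariant morphism of graded algebras
\[
 \phi\colon\ \CS\to A.
\]

\subsection{Covariants in large rank}

\begin{Proposition}\label{prop:covariants}
Fix $j$, and assume that~\eqref{eq:edge} is bijective in degree $j$ for all wedge modules in all ranks.
\begin{itemize}\itemsep=0pt
\item[$(a)$] Let $T$, $T'$ be as in Section~$\ref{ssec:stable}$, and let $r\gg0$. In rank $(r|r)$, every element of $(A_j\otimes\Hom(T,T'))^G$ has entries in the image of $\phi$, and is determined by its restriction to the block subalgebra of the standard partition.
\item[$(b)$] In every rank, $\phi$ kills those relations~\eqref{eq:relations} that have degree $j$.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) Choose a matching $\pi$, with $s=d+e'$ pairs, and exponents $k_1,\dots,k_s\geq0$. On the $i$-th pair place $X^{k_i}$, $Y^{k_i}$, $PX^{k_i}$ or $X^{k_i}Q$, according to the parities of its members. Take the tensor product, and multiply it by a monomial in the coefficients of $\det(1+zX)$. This gives a $G$-invariant matrix with entries in the image of $\phi$. The generating function of these choices is~\eqref{eq:stable}. By Proposition~\ref{prop:stable}, it suffices to show that those of degree $j$ have linearly independent restrictions.

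Consider the entry in which the vector factors carry the basis vectors from the blocks $1,\dots,s$, and each covector factor carries the same block as its partner under $\pi$. By Proposition~\ref{prop:classes}\,(b), only the matching $\pi$ contributes to the restriction of this entry. Its contribution is a fixed nonzero product of some $P_i$ and $Q_i$, times $z_1^{k_1}\cdots z_s^{k_s}$, times a monomial in the elementary symmetric polynomials of $z_1,\dots,z_r$. The elements $z_1,\dots,z_s$ and the first $r-s$ elementary symmetric polynomials are algebraically independent. This gives the claim for $r\geq s+j$.

(b) Each relation in~\eqref{eq:relations} is an invariant matrix of the kind considered in (a), with $s\leq1$. In rank $(r|r)$ its restriction vanishes by Proposition~\ref{prop:classes}\,(b). So the relation holds for $r\gg0$, and then in every rank by Proposition~\ref{prop:classes}\,(a).
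\end{proof}

\section{The cohomology ring}\label{sec:main}

\subsection{Isomorphism theorem: quantum case}

\begin{Theorem}\label{thm:quantum}
Let $q\in\BC$ be a root of unity of odd order $\ell\geq3$, and let $\fu$ be the small quantum supergroup of $\gl(m|n)$. Then $\phi$ induces a $G$-equivariant isomorphism of graded algebras $\CR\iso H^\bullet(\fu,\BC)$.
\end{Theorem}

\begin{proof}
The map~\eqref{eq:edge} is bijective in all degrees. Hence $\phi$ factors through $\CR$, by Proposition~\ref{prop:covariants}\,(b).

\emph{Surjectivity.} Every simple $G$-module is a summand of some $T\otimes T'^*$, with $T$, $T'$ as in Section~\ref{ssec:stable}. So $A_j$ is spanned by entries of classes in the spaces $\Ext^j_\CC(T^{(1)},T'^{(1)})$. By Proposition~\ref{prop:ext}\,(b), these are restrictions of entries of such classes in rank $(r|r)$, with $r$ as large as we wish. They lie in the image of $\phi$ by Propositions~\ref{prop:covariants}\,(a) and~\ref{prop:classes}\,(a).

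\emph{Injectivity in ranks $(m|0)$ and $(0|m)$ with $m\leq\ell$.} We treat the first, the second being symmetric. Here $\CR$ is the ring of functions on the nilpotent cone of $\gl_m$. Put $T=(V_0^*)^{\otimes d}$. The numbers $m-1,\dots,0$ are distinct modulo $\ell$, so no term is ever omitted in $B_1^d\varnothing$. By Proposition~\ref{prop:ext}\,(a) at $t=1$, the dimension of $(A\otimes\End T)^G$ is the number of pairs of words of length $d$ in $m$ letters that have equal content. This is the dimension of the zero weight space of $\End T$. By Kostant's theorem~\cite{ko}, it is also the dimension of $(\CR\otimes\End T)^G$. Every simple constituent of $\CR$ occurs in some $\End T$, so the surjection $\CR\to A$ is bijective.

\emph{Injectivity in general.} Restrict to the block subalgebra of the standard partition. By~\eqref{eq:gl11}, the previous step and the K\"unneth formula, its cohomology ring is $\BC[\CZ]$. By Proposition~\ref{prop:classes}\,(b), this identification can be chosen so that $\CR\to A\to\BC[\CZ]$ is the restriction of functions. The kernel of $\CR\to A$ is $G$-stable, so it vanishes on $G\cdot\CZ$. It is zero by Proposition~\ref{prop:R}\,(a),(b).
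\end{proof}

\subsection{Isomorphism theorem: modular case}

In positive characteristic, tilting modules take the place of semisimplicity. We use the familiar device of tensoring with a large Steinberg module.

\begin{Lemma}\label{lem:steinberg}
Let $\BK$ have positive characteristic.
\begin{itemize}\itemsep=0pt
\item[$(a)$] Every finite-dimensional $G$-module is a quotient of a sum of modules $T\otimes T'^*$, with $T$, $T'$ wedge modules.
\item[$(b)$] Let $M\to M'$ be an injective or surjective morphism of finite-dimensional $G$-modules, where $M$ has a good filtration. Assume that $\dim\Hom_G(E,M)=\dim\Hom_G(E,M')$ for all $E=T\otimes T'^*$ as in $(a)$. If the morphism is injective, or if $\Hom_G(E,M)\to\Hom_G(E,M')$ is surjective for all such $E$, then the morphism is bijective.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Let $F$ be finite-dimensional, and let $\St$ be a Steinberg module whose highest weight stays dominant after adding any weight of $F$ or $F^*$. By the tensor identity and Kempf vanishing, $\St\otimes F$ and its dual have good filtrations. So $\St^*\otimes\St\otimes F$ is a tilting module, and it surjects onto $F$. Every indecomposable tilting $G$-module is a summand of some $T\otimes T'^*$, since these modules are tilting and realize all dominant highest weights.

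(b) In both cases, $\Hom_G(E,M)\to\Hom_G(E,M')$ is bijective by the equality of dimensions. Moreover, $\Ext^1_G(E,M)=0$. Hence $\Hom_G(E,F)=0$ for all $E$, where $F$ is the cokernel of an injective morphism or the kernel of a surjective one. By (a), $F=0$.
\end{proof}

We also need one compatibility between the rings $\CR$ of different ranks. Extension of matrices by zeros defines a surjection $\CR^{r|r}\to\CR^{m|n}$. Composing it with the truncation of $T$ and $T'$ gives a map
\[
 \bigl(\CR_j^{r|r}\otimes\Hom(T,T')\bigr)^G\longrightarrow\bigl(\CR_j^{m|n}\otimes\Hom(T,T')\bigr)^G,
\]
where on each side $G$, $T$, $T'$ are taken in the corresponding rank. By Proposition~\ref{prop:classes}\,(a), the morphism $\phi$ intertwines this map with the truncation of extension classes.

\begin{Theorem}\label{thm:modular}
Let $\BK$ be algebraically closed of odd characteristic $\ell$, and let $\fu$ be the restricted enveloping superalgebra of $\gl(m|n)$. Then $\phi$ induces a $G$-equivariant isomorphism of graded algebras $\CR\iso H^\bullet(\fu,\BK)$.
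\end{Theorem}

\begin{proof}
We show by induction on $j$, for all ranks at once, that $\phi$ induces an isomorphism $\CR_j\iso A_j$. This is clear for $j=0$.

Assume it in degrees less than $j$. By Proposition~\ref{prop:R}\,(c), the modules $A_i$ with $i<j$ have good filtrations. For wedge modules $T$, $T'$, we thus have $\Ext^s_G(T,A_i\otimes T')=0$ whenever $s>0$ and $i<j$. By~\eqref{eq:LHS}, the edge map~\eqref{eq:edge} is bijective in all degrees up to $j$. Proposition~\ref{prop:covariants}\,(b) then shows that $\phi$ induces a map $\CR_j\to A_j$.

By Proposition~\ref{prop:ext}\,(a), the dimension of $\Ext^j_\CC(T^{(1)},T'^{(1)})$ is the same as in the quantum case with the same $\ell$. By Theorem~\ref{thm:quantum}, it equals the dimension of $\Hom_G(T\otimes T'^*,\CR_j)$ computed over $\BC$. By Proposition~\ref{prop:R}\,(c), the latter does not depend on the field. Therefore, over $\BK$,
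\begin{equation}\label{eq:dimensions}
 \dim\Hom_G(T\otimes T'^*,\CR_j)=\dim\Hom_G(T\otimes T'^*,A_j).
\end{equation}

In rank $(r|r)$, the standard partition consists of pairs only. By~\eqref{eq:gl11} and Proposition~\ref{prop:classes}\,(b), the kernel of $\CR_j\to A_j$ vanishes on $\CZ$. Being $G$-stable, it is zero by Proposition~\ref{prop:R}. Hence $\CR_j\to A_j$ is bijective, by~\eqref{eq:dimensions} and Lemma~\ref{lem:steinberg}\,(b).

In rank $(m|n)$, choose $r\geq m,n$. By Proposition~\ref{prop:ext}\,(b), every element of $\Hom_G(T\otimes T'^*,A_j)$ is the truncation of a class in rank $(r|r)$. That class comes from an invariant matrix over $\CR_j^{r|r}$, by the previous paragraph. The compatibility noted before the theorem shows that
\[
 \Hom_G(T\otimes T'^*,\CR_j)\to\Hom_G(T\otimes T'^*,A_j)
\]
is surjective. By Lemma~\ref{lem:steinberg}\,(a), the map $\CR_j\to A_j$ is surjective. It is bijective by~\eqref{eq:dimensions} and Lemma~\ref{lem:steinberg}\,(b).
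\end{proof}

\subsection{Consequences}

\begin{Corollary}
The following hold in both the quantum and the modular case.
\begin{itemize}\itemsep=0pt
\item[$(a)$] The ring $H^\bullet(\fu,\BK)$ is a commutative normal Cohen--Macaulay domain, generated in degrees $2$ and $\ell$. As a $G$-module it has a good filtration.
\item[$(b)$] If $|m-n|=c\ell+s$ with $0\leq s<\ell$, its Krull dimension is $m^2+n^2-\ell c^2-(2c+1)s$.
\item[$(c)$] For $n=0$, the odd cohomology vanishes, and $H^{2\bullet}(\fu,\BK)$ is the reduced coordinate ring of $\{x\in\gl_m\mid x^\ell=0\}$. In particular, this describes the restricted cohomology ring of $\gl_m$ for every $m$ in every odd characteristic.
\end{itemize}
\end{Corollary}

\begin{proof}
Parts (a) and (c) combine Theorems~\ref{thm:quantum} and~\ref{thm:modular} with Proposition~\ref{prop:R}. For (b), use the dense set from the proof of Proposition~\ref{prop:R}\,(b). Its generic $G$-orbits depend on $\min(m,n)$ parameters. Their stabilizer is the product of a torus of dimension $\min(m,n)$ with the centralizer of a nilpotent matrix of type $(\ell^c,s)$, which has dimension $\ell c^2+(2c+1)s$.
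\end{proof}

\begin{Remark}\label{rem:osp}
Remark~\ref{rem:MV} suggests an answer for the orthosymplectic quantum supergroups of~\cite{ht}. We expect the cohomological variety of $\mathfrak{osp}(m|2n)$ to agree, up to a finite morphism, with the slice to an orbit of type $((\ell-1)^{2n},1^m)$ in $\{x\in\mathfrak{so}_{m+2n(\ell-1)}\mid x^\ell=0\}$. We have not proved this. Our argument relies on the decomposition~\eqref{eq:triangular}, which is not available for general orthosymplectic superalgebras.
\end{Remark}

\end{document}
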